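\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definitionnonum}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\overline{\mathbb{B}}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}

\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\begin{document}

\title[Proper branched coverings with compact branch set]{Proper branched coverings of the ball with compact branch set}
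\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider continuous, open and discrete maps from the unit ball of $\R^d$ into $\R^d$, $d\geq 3$, which are proper as maps onto their image. Vuorinen asked whether such a map must be injective if its branch set is compact. This is known to be so when $d=3$.

We show that the answer is positive if and only if $d\neq 4$. In dimension four we construct a counterexample of degree $120$, and we prove that no other degree can occur. We also show that there is no quasiregular counterexample in any dimension. One preliminary step is similar to the method used by Nicks and Sixsmith to count the complementary components of quasi-Fatou components.
\end{abstract}
\maketitle
\blfootnote{2020 \itshape Mathematics Subject Classification. \normalfont Primary 57M12; Secondary 30C65, 57K40, 20J06.}

\section{Introduction}
In the plane, the map $z\mapsto z^2$ takes the unit disc properly onto itself and fails to be locally injective only at the origin. In space it is much harder to keep the branching of a map away from the boundary. For example, the winding map branches along a disc of codimension two which runs out to the boundary of the ball; see \cite{Rickman, VuorinenBook} for background on open discrete maps and quasiregular maps. The aim of this paper is to decide when the branching can be confined to a compact set.

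We begin with the precise question. Let $\B^d$ denote the open unit ball of $\R^d$.
\begin{definitionnonum}\normalfont
A map $f:\B^d\to\R^d$ is a \emph{proper branched covering} if it is continuous, open and discrete, and every compact subset of $f(\B^d)$ has compact preimage. Its \emph{branch set} $B_f$ consists of the points at which it is not a local homeomorphism.
\end{definitionnonum}
The following problem goes back to Vuorinen's paper \cite{Vuorinen79} of 1979, and is among the open problems listed in \cite{VuorinenBook}.
\begin{question}
Suppose that $d\geq 3$, and that $f:\B^d\to\R^d$ is a proper branched covering such that $B_f$ is compact. Must $f$ be injective?
\end{question}
The strongest partial answers known to us are collected in the next theorem. Case (a) was noted by Vuorinen, and the other cases are due to Kauranen, Luisto and Tengvall \cite{KLT}.
\begin{theorema}
The answer is positive in each of the following cases:
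\begin{enumerate}[(a)]
\item $f(\B^d)=\B^d$;
\item $d=3$;
\item $B_f$ is empty;
\item the fundamental group at infinity of $f(\B^d)$ is torsion free.
\end{enumerate}
\end{theorema}
The difficulty is that nothing is assumed about the shape of the image, and that there is no Riemann--Hurwitz formula to determine it. Nicks and Sixsmith met the same difficulty in quasiregular dynamics, when extending a theorem of Kisaka and Shishikura \cite{KS} on the connectivity of Fatou components. Their idea was to follow the complement of a domain through the map, using the fact that each component of a preimage is mapped onto its target. They obtained the following \cite[Theorem 3.1]{NS}.
\begin{theoremb}
Suppose that $f:\R^d\to\R^d$ is continuous, open and discrete, and that $U$ is a bounded component of the preimage of a domain $U'$. Then $f$ maps $U$ onto $U'$, and the outer boundary of $U$ onto that of $U'$. Moreover, $U'$ has no more complementary components than $U$.
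\end{theoremb}
In the setting of Vuorinen's question, a similar elementary argument shows that the part of $f(\B^d)$ near the boundary has connected preimage, and so that the complement of $f(\B^d)$ in $\widehat{\R^d}:=\R^d\cup\{\infty\}$ is connected. We then go beyond counting components, and determine how the cohomology of the image and of its complement is constrained by the map. This leaves only one possibility for a counterexample. Here the \emph{degree} of $f$ is the number of preimages of a point of $f(\B^d)$, counted with multiplicity.
\begin{theorem}
\label{theo:positive}
Suppose that $d\geq 3$, and that $f:\B^d\to\R^d$ is a proper branched covering such that $B_f$ is compact. Then either $f$ is injective, or $d=4$ and $f$ has degree $120$.
\end{theorem}
Our second result shows that the exceptional case occurs. Together, these two theorems answer the question in every dimension.
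\begin{theorem}
\label{theo:example}
There is a proper branched covering $f:\B^4\to\R^4$ of degree $120$ such that $B_f$ is compact. The image of $f$ is a bounded contractible domain whose boundary is homeomorphic to the Poincar\'e homology sphere, and $f$ extends continuously to $\partial\B^4$ as the universal covering of this boundary.
\end{theorem}
\begin{remark}\normalfont
Several of the ideas in the proofs have a history. Splitting the cohomology of a hypersurface between its two sides goes back to Hantzsche \cite{Hantzsche}, and the three-dimensional space forms that embed in $\R^4$ were found by Crisp and Hillman \cite{CH}. Turning a map into a branched covering one handle at a time is in the spirit of Edmonds \cite{Edmonds} in dimension three, and of Piergallini and Zuddas \cite{PZ2} in dimension four. The device of allowing one wild point is taken from \cite{PZ1}.
\end{remark}
The question is of particular interest for quasiregular maps. Our final result shows that for these the exceptional case disappears.
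\begin{theorem}
\label{theo:qr}
Suppose that $d\geq 3$, and that $f:\B^d\to\R^d$ is a quasiregular proper branched covering such that $B_f$ is compact. Then $f$ is injective, and so is quasiconformal.
\end{theorem}

The paper is arranged as follows. Section~\ref{S:defs} contains definitions and the known results that we need. In Section~\ref{S:shells} we study a proper branched covering near the boundary of the ball. Theorem~\ref{theo:positive} is deduced in Section~\ref{S:positive}. Theorem~\ref{theo:example} is proved in Section~\ref{S:example}, which is independent of the two sections before it, and Theorem~\ref{theo:qr} is proved in Section~\ref{S:qr}.

\section{Definitions and background results}
\label{S:defs}
\subsection{Open discrete maps}
We write $\cB^d$ for the closed unit ball and $S^{d-1}$ for its boundary. For $0<r<1$ we set
$$
K_r:=\{x\in\R^d:|x|\leq r\}\quad\text{and}\quad A_r:=\{x\in\R^d : r<|x|<1\}.
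$$
Homology and cohomology have integer coefficients unless others are shown.

A proper branched covering $f$ either preserves or reverses orientation. The sum of the local indices over $f^{-1}(y)$ is finite, is independent of $y\in f(\B^d)$, and equals the absolute value of the topological degree; see \cite{Vaisala66} and \cite[Section I.4]{Rickman}. This number is the degree of $f$, and it is $1$ exactly when $f$ is injective. We use the following standard fact.
\begin{lemma}
\label{lemm:transfer}
Suppose that $U$ is a connected oriented $d$-manifold, and that $g:\B^d\to U$ is a proper continuous map of topological degree $k$. Then $kH_j(U)=0$, for $j\geq 1$.
\end{lemma}
\begin{proof}
By Poincar\'e duality, each class in $H_j(U)$ has the form $a\cap[U]$ with $a\in H^{d-j}_c(U)$. We have $k\,(a\cap[U])=g_*(g^*a\cap[\B^d])$, and $H_j(\B^d)=0$.
\end{proof}

\subsection{Groups with periodic cohomology}
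We say that a finite group $G$ \emph{has period $d$} if there exists $i\geq 1$ such that $H^i(G;M)\cong H^{i+d}(G;M)$ for every $G$-module $M$. All Sylow subgroups of such a group are cyclic or generalised quaternion. For this, and for part (a) below, see \cite[Section VI.9]{Brown}. Part (b) is due to Swan \cite{Swan}, and part (c) follows from Suzuki's classification \cite{Suzuki}.
\begin{lemma}
\label{lemm:periodic}
Suppose that $G$ is a non-trivial finite group which has period $d$.
\begin{enumerate}[(a)]
\item For each prime $p$ dividing $|G|$ there is an even divisor $\pi_p$ of $d$, called the $p$-period, with the following property. The $p$-primary part of $H^{\pi_p}(G)$ is cyclic, and is generated by a class all of whose powers are non-zero.
\item If $|G|$ is even, then $\pi_2\in\{2,4\}$. If $p$ is odd and $P$ is a Sylow $p$-subgroup, then $\pi_p$ is twice the index of the centraliser of $P$ in its normaliser.
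\item If $G$ is perfect, then $G\cong\SL(2,\ell)$ for some prime $\ell\geq 5$.
\end{enumerate}
\end{lemma}

\subsection{Branched coverings in low dimensions}
Suppose that $Y$ and $V$ are compact manifolds of the same dimension, possibly with boundary. By a \emph{branched covering} $\Phi:Y\to V$ we mean a continuous, open and discrete map such that $\Phi^{-1}(\partial V)=\partial Y$. Such maps can be glued. Indeed, if the target of a continuous map is covered by a locally finite family of closed sets, and the map is open and discrete from the preimage of each set to that set, then the map is open and discrete.

A \emph{simple covering} is an orientation-preserving branched covering between oriented manifolds of dimension at most three, with the following properties. Each fibre contains at most one branch point, the local model at a branch point is $z\mapsto z^2$ or $(z,t)\mapsto(z^2,t)$, and the branch values form a tame submanifold. In dimension one this is just an orientation-preserving covering.

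We pass freely between smooth and piecewise linear structures, as is permissible in dimensions at most four. The first extension result is classical when $k=2$, and is due to Berstein and Edmonds \cite[Section 6]{BE} when $k=3$.
\begin{lemma}
\label{lemm:BE}
Suppose that $P$ is a compact connected oriented manifold of dimension $k\in\{2,3\}$ with non-empty boundary, and that $\partial P$ is connected if $k=3$. Then each simple covering $\partial P\to S^{k-1}$ of degree at least $3$ extends to a simple covering $P\to\cB^k$.
\end{lemma}
The second combines theorems of Piergallini and Zuddas, and of Bobtcheva and Piergallini.
\begin{lemma}
\label{lemm:PZ}
Suppose that $m\geq 4$. Then every closed connected oriented $3$-manifold has a simple covering of degree $m$ onto $S^3$. Moreover, suppose that $R$ is a compact connected oriented piecewise linear $4$-manifold with two boundary components, and that these are mapped onto the two boundary components of $S^3\times[0,1]$ by simple coverings of degree $m$. Then these maps extend to a branched covering $R\to S^3\times[0,1]$.
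\end{lemma}
\begin{proof}
A simple covering of $S^3$ is called \emph{ribbon fillable} if it bounds a simple covering of the $4$-ball branched over a ribbon surface. Every closed connected oriented $3$-manifold $M$ has a ribbon fillable covering of degree $3$ \cite{Montesinos}, and so, by adding trivial sheets, one of degree $m$. If both boundary maps are ribbon fillable, then the extension exists by \cite[Theorem 1.2]{PZ1}; see also \cite{PZ2}.

By \cite{BP}, any two simple coverings $M\to S^3$ of the same degree $m\geq4$ are related, up to a homeomorphism of $M$, by finitely many isotopies and Montesinos moves. A move alters the covering only over a $3$-ball $O$, and the preimage of $O$ is a disjoint union of $3$-balls both before and after the move. Take the product covering over $(S^3\setminus\inte O)\times[0,1]$, and the old and new coverings over $O\times\{0\}$ and $O\times\{1\}$. The preimage of $\partial(O\times[0,1])$ is then a disjoint union of $3$-spheres, and we extend over $O\times[0,1]$ by coning. This gives a branched covering $M\times[0,1]\to S^3\times[0,1]$ which joins the two coverings. Placing such maps in a collar of $\partial R$ reduces the lemma to the ribbon fillable case.
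\end{proof}

\subsection{Topological and quasiconformal four-manifolds}
Let $\Sigma$ denote the Poincar\'e homology sphere. This is the quotient of $S^3$ by a free linear action of the group $\SL(2,5)$, which has order $120$. It bounds the $E_8$ plumbing, a compact simply connected smooth $4$-manifold with intersection form $E_8$.

The first result below is due to Freedman \cite{Freedman}; the embedding exists because the double of $\Delta$ is a homotopy sphere, and so is homeomorphic to $S^4$. The second is due to Quinn; see \cite[Section 8.2]{FQ}.
\begin{lemma}
\label{lemm:Freedman}
There is a compact contractible topological $4$-manifold $\Delta$ with boundary $\Sigma$. The manifold $\Delta\cup(\Sigma\times[0,1])$, obtained by attaching a collar along $\Sigma\times\{0\}$, embeds topologically in $\R^4$.
\end{lemma}
\begin{lemma}
\label{lemm:Quinn}
Suppose that $Y$ is a compact connected topological $4$-manifold, and that $q\in\inte Y$. Then any smooth structure on $\partial Y$ extends to $Y\setminus\{q\}$.
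\end{lemma}
A \emph{quasiconformal structure} on a manifold is an atlas whose transition maps are locally quasiconformal. Donaldson and Sullivan \cite{DS} showed that the gauge-theoretic obstruction to definite even intersection forms applies to such structures. We need the following case, and only for Theorem~\ref{theo:qr}.
\begin{lemma}
\label{lemm:DS}
A closed simply connected $4$-manifold with intersection form $\pm E_8$ has no quasiconformal structure.
\end{lemma}

\section{Outer shells under a proper, open, discrete map}
\label{S:shells}
Throughout this section $f:\B^d\to\R^d$ is a proper branched covering, and
$$
W:=f(\B^d),\qquad C:=\widehat{\R^d}\setminus W.
$$
For an open manifold $U$ and an abelian group $\Lambda$ we set
$$
H^j_\infty(U;\Lambda):=\varinjlim H^j(U\setminus K;\Lambda),
$$
where $K$ runs through the compact subsets of $U$. The \v{C}ech cohomology $\check H^j(C;\Lambda)$ is the direct limit of the cohomology of the open neighbourhoods of $C$. Restriction gives maps from both $H^j(W;\Lambda)$ and $\check H^j(C;\Lambda)$ to $H^j_\infty(W;\Lambda)$.

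Our main tool is the following result, which is loosely analogous to Theorem~B.
\begin{theorem}
\label{theo:shells}
Suppose that $d\geq3$, that $B_f$ is compact, and that $f$ has degree $m$. Then there are domains $N_1\supset N_2\supset\cdots$ in $W$, and a group $G$ of order $m$, such that:
\begin{enumerate}[(i)]
\item each $W\setminus N_k$ is compact, each compact subset of $W$ misses $N_k$ for large $k$, and each $\widetilde N_k:=f^{-1}(N_k)$ is connected;\label{it:shell}
\item $f:\widetilde N_k\to N_k$ is a regular covering with deck group $G$, for each $k$;\label{it:deck}
\item $C$ is connected, and for $1\leq j\leq d-2$ restriction gives an isomorphism
$$
H^j(W;\Lambda)\oplus\check H^j(C;\Lambda)\to H^j_\infty(W;\Lambda);
$$\label{it:split}
\item $G$ has period $d$, and the map $\varphi:H^j(G;\Lambda)\to H^j_\infty(W;\Lambda)$ induced by the coverings in \emph{(\ref{it:deck})} is bijective for $j\leq d-2$ and injective for $j=d-1$.\label{it:group}
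\end{enumerate}
\end{theorem}
We need two propositions. In the first, the set $W\setminus N(r)$ plays the role of the topological hull in \cite{NS}.
\begin{proposition}
\label{prop:outer}
Suppose that $0<r<1$. Then $W\setminus f(K_r)$ has a unique component $N(r)$ such that $W\setminus N(r)$ is compact. The set $f^{-1}(N(r))$ is connected and lies in $A_r$.
\end{proposition}
\begin{proof}
Since $f^{-1}(f(K_r))$ is compact, there exists $s<1$ such that $f(A_s)$ misses $f(K_r)$. Let $N(r)$ be the component of $W\setminus f(K_r)$ which contains the connected set $f(A_s)$. Then $W\setminus N(r)$ is a closed subset of $f(K_s)$, and so is compact. As $W$ is not compact, $N(r)$ is unique and is not contained in $f(K_s)$.

Let $U$ be a component of $f^{-1}(N(r))$. The map $f:U\to N(r)$ is open and proper, and so is onto. Hence $U\not\subset K_s$. It follows that $U$ meets $A_s$, and so contains it. Thus there is only one such component. It clearly misses $K_r$.
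\end{proof}
\begin{proposition}
\label{prop:spectral}
Suppose that a finite group $H$ acts freely on a $d$-manifold $U_1$, and that $U_1\supset U_2\supset\cdots$ are invariant open sets. Then, for each $H$-module $M$, there is a first quadrant spectral sequence
$$
E_2^{i,j}=H^i\bigl(H;\varinjlim H^j(U_k;M)\bigr)\Longrightarrow\varinjlim H^{i+j}(U_k/H;M).
$$
The right-hand side, in which $M$ is a local system, vanishes for $i+j>d$.
\end{proposition}
\begin{proof}
Take the direct limit of the Cartan--Leray spectral sequences of the coverings $U_k\to U_k/H$; see \cite[Section VII.7]{Brown}. Direct limits are exact, and they commute with the cohomology of a finite group. The last statement holds because $U_k/H$ is a $d$-manifold.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{theo:shells}]
Choose $r_0$ such that $B_f\subset K_{r_0}$, and set $N_0:=N(r_0)$ and $\widetilde N_0:=f^{-1}(N_0)$. Choose $r_1>r_0$ such that $A_{r_1}\subset\widetilde N_0$. Extend these to a sequence $(r_k)$ which increases to $1$, and set $N_k:=N(r_k)$. Part (\ref{it:shell}) follows from Proposition~\ref{prop:outer}.

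For (\ref{it:deck}), note that $f:\widetilde N_0\to N_0$ is a proper local homeomorphism, and so is a covering of degree $m$. Suppose that $x,x'\in\widetilde N_1$ have the same image. We have $\widetilde N_1\subset A_{r_1}\subset\widetilde N_0$, and $A_{r_1}$ is simply connected since $d\geq 3$. Hence there is a continuous map $g:A_{r_1}\to\widetilde N_0$ such that $f\circ g=f$ and $g(x)=x'$. It sends $\widetilde N_1$ into itself, and so is a deck transformation of the connected finite covering $\widetilde N_1\to N_1$. This covering is therefore regular. Its deck group $G$ has order $m$ and preserves each $\widetilde N_k$, which proves (\ref{it:deck}).

For (\ref{it:split}), apply the Mayer--Vietoris sequence to the cover of $\widehat{\R^d}$ by $W$ and an open neighbourhood of $C$, and take the direct limit. This gives the exact sequence
$$
H^j(\widehat{\R^d};\Lambda)\to H^j(W;\Lambda)\oplus\check H^j(C;\Lambda)\to H^j_\infty(W;\Lambda)\to H^{j+1}(\widehat{\R^d};\Lambda).
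$$
The outer terms vanish for $1\leq j\leq d-2$. Also, $H^0_\infty(W)=\Z$ by (\ref{it:shell}). The case $j=0$ therefore shows that $\check H^0(C)$ has rank one, and so $C$ is connected.

Finally we prove (\ref{it:group}). Each $\widetilde N_k$ contains a shell $A_r$, and each shell contains some $\widetilde N_k$. Hence
$$
\varinjlim H^j(\widetilde N_k)=H^j_\infty(\B^d)=H^j(S^{d-1}).
$$
We claim that $G$ acts trivially on $H^{d-1}_\infty(\B^d)\cong\Z$. The connecting map $H^{d-1}_\infty(W)\to H^d_c(W)$ is onto, since $H^d(W)=0$, and $f^*:H^d_c(W)\to H^d_c(\B^d)$ is multiplication by $\pm m$. So the image of $H^{d-1}_\infty(W)$ in $H^{d-1}_\infty(\B^d)$ is non-zero. This image is fixed pointwise by $G$, and the claim follows.

Now apply Proposition~\ref{prop:spectral} to the sets $\widetilde N_k$. Only the rows $j=0$ and $j=d-1$ of the spectral sequence can be non-zero, and both are equal to $H^*(G;M)$. Since the limit vanishes in degrees greater than $d$, the differential $H^i(G;M)\to H^{i+d}(G;M)$ is an isomorphism for $i\geq 2$. Thus $G$ has period $d$. If $M=\Lambda$, with trivial action, then $\varphi$ is the edge map from the row $j=0$. It is bijective below degree $d-1$ and injective in that degree, because there is no non-zero row between the two.
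\end{proof}

\section{Proof of Theorem~\ref{theo:positive}}
\label{S:positive}
Suppose that $f$ satisfies the hypotheses of Theorem~\ref{theo:positive} and is not injective. We use the notation of Section~\ref{S:shells}, so that $G$ is a non-trivial group which has period $d$. We first prove two lemmas.
\begin{lemma}
\label{lemm:period}
We have $\pi_p=d$, for every prime $p$ which divides $|G|$.
\end{lemma}
\begin{proof}
Write $\pi:=\pi_p$ and $d=k\pi$, and suppose that $k\geq 2$. Then $2\leq\pi\leq d-2$. Let $u$ generate the $p$-primary part of $H^\pi(G)$, as in Lemma~\ref{lemm:periodic}(a). By Theorem~\ref{theo:shells},
$$
H^\pi(G)\cong H^\pi(W)\oplus\check H^\pi(C).
$$
A cyclic $p$-group is not a non-trivial direct sum, and so $u$ lies in one of the summands. Let $T$ be the corresponding set, $W$ or $C$. Then $\varphi(u)$ is the restriction of a class $u'\in\check H^\pi(T)$ of finite order. (For the manifold $W$, \v{C}ech and singular cohomology agree.)

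Let $\beta$ be the Bockstein map of the sequence $0\to\Z\to\Q\to\Q/\Z\to0$. Since $u'$ has finite order, $u'=\beta w'$ for some $w'\in\check H^{\pi-1}(T;\Q/\Z)$. By Theorem~\ref{theo:shells} part (\ref{it:group}), the restriction of $w'$ equals $\varphi(w)$ for some $w\in H^{\pi-1}(G;\Q/\Z)$. The map $\varphi$ is induced by the classifying maps of the coverings $\widetilde N_k\to N_k$, and so commutes with $\beta$ and with cup products. In particular, $\beta w=u$.

Next we use the fact that both $W$ and $C$ are connected. By Alexander duality,
$$
\check H^{d-1}(C;\Q/\Z)=0\quad\text{and}\quad H_{d-1}(W)=0.
$$
The second equation gives $H^{d-1}(W;\Q/\Z)=\operatorname{Hom}(H_{d-1}(W),\Q/\Z)=0$. Hence, whichever set $T$ is, the class $w'(u')^{k-1}$ of degree $d-1$ is zero. It follows that $\varphi(wu^{k-1})=0$. As $\varphi$ is injective in degree $d-1$, we obtain $wu^{k-1}=0$. So $u^k=\beta(wu^{k-1})=0$, which contradicts the choice of $u$.
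\end{proof}
\begin{lemma}
\label{lemm:perfect}
If $d=4$, then $G$ is perfect.
\end{lemma}
\begin{proof}
By Theorem~\ref{theo:shells} and Alexander duality,
\begin{equation}
\label{eq:H2}
H^2(G)\cong H^2(W)\oplus\check H^2(C)\cong H^2(W)\oplus H_1(W).
\end{equation}
In particular $H_1(W)$ is finite. Suppose that it is non-zero. Then, for some prime $p$, there is a connected cyclic covering $W'\to W$ of degree $p$. The map $f$ lifts to a proper map $\B^4\to W'$ of non-zero degree. By Lemma~\ref{lemm:transfer}, the reduced homology groups of $W$ and $W'$ have finite exponent, and so are direct sums of finite cyclic groups.

The homology of $W$ with coefficients in $\F_p$ is finite-dimensional. In degrees $1$ and $2$ this follows from parts (\ref{it:split}) and (\ref{it:group}) of Theorem~\ref{theo:shells}, and in degree $3$ it follows from Alexander duality, since $C$ is connected. Write $\chi_p$ for the Euler characteristic computed over $\F_p$. The module $\F_p[\Z/p]$ has a filtration with $p$ quotients, each isomorphic to the trivial module $\F_p$. Hence $H_*(W';\F_p)$ is also finite-dimensional, and
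$$
\chi_p(W')=p\,\chi_p(W).
$$
However, by the universal coefficient theorem, each finite cyclic summand of the integral homology contributes equally in two consecutive degrees. So $\chi_p(W')=\chi_p(W)=1$, which is a contradiction.

Thus $H_1(W)=0$. As $H_2(W)$ is a torsion group, we also have $H^2(W)=0$. By (\ref{eq:H2}), the group $\operatorname{Hom}(G,\Q/\Z)\cong H^2(G)$ is trivial, as required.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{theo:positive}]
Let $p$ be the least prime which divides $|G|$, and let $P$ be a Sylow $p$-subgroup. Suppose that $p$ is odd, so that $P$ is cyclic. The index of the centraliser of $P$ in its normaliser then divides both $p-1$ and $|G|$, and so equals $1$. By Lemma~\ref{lemm:periodic}(b) it follows that $\pi_p\in\{2,4\}$, whether $p$ is odd or even. Since $d\geq3$, Lemma~\ref{lemm:period} gives $d=4$.

By Lemma~\ref{lemm:perfect} and Lemma~\ref{lemm:periodic}(c), we have $G\cong\SL(2,\ell)$ for a prime $\ell\geq5$. The upper triangular matrices induce $(\ell-1)/2$ automorphisms of the unipotent Sylow $\ell$-subgroup, and so $\pi_\ell=\ell-1$. By Lemma~\ref{lemm:period} again, $\ell=5$. Hence
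\begin{equation}
\label{eq:G}
G\cong\SL(2,5),
\end{equation}
and $f$ has degree $120$.
\end{proof}

\section{Proof of Theorem~\ref{theo:example}}
\label{S:example}
The example is obtained from the following extension theorem. By a \emph{$2$-handlebody} we mean a compact oriented smooth $4$-manifold made from one $0$-handle and finitely many $1$- and $2$-handles. Its boundary is connected.
\begin{theorem}
\label{theo:extension}
Suppose that $V$ is a $2$-handlebody, that $Y$ is a compact connected oriented topological $4$-manifold, and that $h:Y\to V$ is continuous. Suppose also that $h_*:\pi_1(Y)\to\pi_1(V)$ is onto, and that $h$ restricts to an orientation-preserving covering $\partial Y\to\partial V$ of degree $m\geq4$. Then $h|_{\partial Y}$ extends to a branched covering $\Phi:Y\to V$.
\end{theorem}
We shall define $\Phi$ over the $2$-handles, then over the $1$-handles, and lastly over the $0$-handle. The last step uses the following lemma, whose proof follows the treatment of closed topological manifolds in \cite{PZ1}.
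\begin{lemma}
\label{lemm:fill}
Suppose that $Z$ is a compact connected oriented topological $4$-manifold with connected boundary. Then each simple covering $c:\partial Z\to S^3$ of degree $m\geq4$ extends to a branched covering $Z\to\cB^4$.
\end{lemma}
\begin{proof}
Fix $q\in\inte Z$, and give $Z\setminus\{q\}$ a piecewise linear structure by Lemma~\ref{lemm:Quinn}. We choose compact connected neighbourhoods $Z=Z_0\supset Z_1\supset\cdots$ of $q$ which shrink to $q$, as follows. Given $Z_k$, take a small ball about $q$ in a topological chart inside $\inte Z_k$. In this ball take a compact connected neighbourhood of $q$ with piecewise linear boundary, and let $Z_{k+1}$ be its union with its bounded complementary components in the chart. Both $Z_{k+1}$ and its complement in the chart are connected, and so $\partial Z_{k+1}$ is connected. Hence $R_k:=Z_k\setminus\inte Z_{k+1}$ has two boundary components, and it is connected because $Z_k$ is.

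By Lemma~\ref{lemm:PZ} we can choose simple coverings of degree $m$ from $\partial Z_k$ onto $\{|x|=2^{-k}\}$, starting with $c$, and extend them to branched coverings from $R_k$ onto $\{2^{-k-1}\leq|x|\leq2^{-k}\}$. Glue these maps together, and send $q$ to $0$. The resulting map takes $Z_k$ onto $\{|x|\leq2^{-k}\}$, and so it is continuous and open at $q$. All its fibres are finite. It is therefore a branched covering.
\end{proof}
Now suppose that $V$, $Y$ and $h$ are as in Theorem~\ref{theo:extension}. By adding a cancelling pair of handles, we can assume that $V$ has at least one $2$-handle. Let $D_1,\dots,D_n$ be the cocores of the $2$-handles. Fix $q\in\inte Y$. Pull back the smooth structure of $\partial V$ to $\partial Y$, and extend it to $Y\setminus\{q\}$ by Lemma~\ref{lemm:Quinn}.

We call $h$ \emph{regular} if it maps $\inte Y$ into $\inte V$, maps a neighbourhood of $q$ to a single point outside the discs $D_j$, is smooth on $Y\setminus\{q\}$, and is transverse to these discs. This can be arranged by a homotopy fixed on $\partial Y$. Each $F_j:=h^{-1}(D_j)$ is then a compact oriented surface, and $h:\partial F_j\to\partial D_j$ is a covering of degree $m$.

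For a sufficiently thin tubular neighbourhood $D_j\times\cB^2$ of $D_j$, we can identify its preimage with $F_j\times\cB^2$ in such a way that $h$ preserves the second coordinate and is a product map on $\partial F_j\times\cB^2$. We set
$$
V':=V\setminus\bigcup_j(D_j\times\B^2)\quad\text{and}\quad Y':=h^{-1}(V')=Y\setminus\bigcup_j(F_j\times\B^2).
$$
Then $V'$ consists of a $0$-handle and $1$-handles. The manifold $Y'$ is connected, because the surfaces $F_j$ have codimension two.
\begin{lemma}
\label{lemm:connected}
The map $h$ is homotopic, relative to $\partial Y$, to a regular map for which every $F_j$ is connected.
\end{lemma}
\begin{proof}
Suppose that $h$ is regular. We first show that $h_*:\pi_1(Y')\to\pi_1(V')$ is onto. Let $\rho:V''\to V'$ be the covering which corresponds to the image of $h_*$, and lift $h$ to $Y'\to V''$. Since $h:Y'\to V'$ has degree $m\neq0$, the covering $\rho$ is finite and the lift has non-zero degree. So the lift is onto. Each component of $\rho^{-1}(D_j\times S^1)$ therefore contains the image of a circle $\{x\}\times S^1$ with $x\in F_j$. It follows that this component covers $D_j\times S^1$ exactly once. Hence $\rho$ extends to an unbranched covering of $V$, and $h:Y\to V$ lifts to it. As $\pi_1(Y)\to\pi_1(V)$ is onto, this covering is trivial, which proves the claim.

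Suppose that some $F_j$ is disconnected. It suffices to reduce the number of its components without changing the other surfaces. Take interior points $x_0$ and $x_1$ in different components of $F_j$, and fix $e\in S^1$. By the claim, there is a path $\alpha$ in $Y'$ from $(x_0,e)$ to $(x_1,e)$ whose image is homotopic in $V'$, with fixed endpoints, to a path in $\inte D_j\times\{e\}$. We can take $\alpha$ to be a smooth arc which misses $q$ and meets $\partial Y'$ only at its ends. By the homotopy extension property, we can change $h$ on $Y'$, relative to $\partial Y'$ and keeping its values in $V'$, so that $h(\alpha)\subset\inte D_j\times\{e\}$. After a small perturbation $h$ is again regular, and none of the surfaces has changed.

Extend $\alpha$ radially to an arc from $x_0$ to $x_1$. Let $N$ be a thin smooth $4$-ball about this arc, with boundary transverse to $F_j$. We can assume that $h(N)$ lies in an open tubular neighbourhood $\inte D_j\times\R^2$ which misses the other discs. On $N$ we write $h=(h_1,h_2)$ in these coordinates. The oriented link $L:=F_j\cap\partial N$ is the zero set of $h_2$ on $\partial N$. Let $S\subset N$ be a connected, oriented, properly embedded surface which agrees with $F_j$ near $\partial N$; for example, a Seifert surface for $L$ pushed into $N$.

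The linking number with $S$ defines a class in $H^1(N\setminus S)$. Its restriction to $\partial N\setminus L$ is the class of $h_2/|h_2|$, since both take the value $1$ on every meridian of $L$. So $h_2/|h_2|$ extends from a collar of $\partial N$ to a map $N\setminus S\to S^1$. This map has degree one on the meridians of $S$, and so near $S$ it can be taken to be the angular coordinate of a trivialisation of the normal bundle. Multiplying by a suitable non-negative function, we obtain a smooth map $N\to\R^2$ which agrees with $h_2$ near $\partial N$, has $0$ as a regular value, and has zero set $S$.

Replace $h_2$ by this map. The new map $h$ is regular, and is homotopic to the old one because $\R^2$ is convex. The surface $F_j$ is replaced by $(F_j\setminus N)\cup S$, which has fewer components.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{theo:extension}]
By Lemma~\ref{lemm:connected}, we can assume that $h$ is regular and that each $F_j$ is connected. By Lemma~\ref{lemm:BE}, the covering $\partial F_j\to\partial D_j$ extends to a simple covering $\phi_j:F_j\to D_j$, which we take to be smooth. We define
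$$
\Phi:=\phi_j\times\id\quad\text{on }F_j\times\cB^2.
$$
These maps and $h|_{\partial Y}$ together determine a simple covering $b:\partial Y'\to\partial V'$ of degree $m$. Its branch values form a link in $\partial V'$. Since each $D_j$ is convex, $b$ is homotopic to $h|_{\partial Y'}$. Hence $b$ extends to a continuous map $h':Y'\to V'$. \\

Next we deal with the $1$-handles of $V'$. Let $Q_1,\dots,Q_g$ be their cocores, which are $3$-balls. Let $E\subset\inte D_1$ be a closed disc whose interior contains the branch values of $\phi_1$. For $e\in S^1$, the disc $E\times\{e\}$ lies in $\partial V'$, and its preimage under $b$ is connected because $F_1$ is connected. Choose $g+1$ of these discs, $E_0,\dots,E_g$.

In a connected $3$-manifold, any two ordered families of $g+1$ disjoint smooth discs are ambient isotopic. So, after moving the handles by an isotopy, we can assume that $E_i\subset\partial Q_i$ for $1\leq i\leq g$, and that $E_0$ misses every $Q_i$. After a further small isotopy, fixed on these discs, the spheres $\partial Q_i$ meet a thin tubular neighbourhood of the link of branch values in meridian discs. Every component of $b^{-1}(\partial Q_i)$ is mapped onto $\partial Q_i$, and so meets the connected set $b^{-1}(E_i)$. Thus the surface $b^{-1}(\partial Q_i)$ is connected.

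By a homotopy relative to $\partial Y'$, we can assume that $h'$ maps $\inte Y'$ into $\inte V'$, is constant near $q$ with value outside the balls $Q_i$, and is elsewhere smooth and transverse to these balls. Let $P_i$ be the component of $(h')^{-1}(Q_i)$ which contains $b^{-1}(\partial Q_i)$. The $P_i$ are disjoint, compact, connected, oriented $3$-manifolds, and $\partial P_i=b^{-1}(\partial Q_i)$. By Lemma~\ref{lemm:BE}, the map $b|_{\partial P_i}$ extends to a simple covering $\psi_i:P_i\to Q_i$. Choose thin product neighbourhoods $P_i\times[-1,1]$ and $Q_i\times[-1,1]$ such that $b$ is a product map on $\partial P_i\times[-1,1]$. We define
$$
\Phi:=\psi_i\times\id\quad\text{on }P_i\times[-1,1].
$$
The map $h'$ is not needed any further. \\

It remains to define $\Phi$ on
$$
Z:=Y'\setminus\bigcup_i\bigl(P_i\times(-1,1)\bigr).
$$
The corresponding part of $V'$ is a $4$-ball, and the maps already defined give a simple covering of degree $m$ from $\partial Z$ onto the boundary of this ball. This boundary is connected and contains $E_0$, whose preimage is connected. Hence $\partial Z$ is connected. Since $Y'$ is connected, each component of $Z$ has non-empty boundary, and so $Z$ is connected too. We extend $\Phi$ over $Z$ by Lemma~\ref{lemm:fill}. The pieces glue together to give the required branched covering.
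\end{proof}
\begin{proof}[Proof of Theorem~\ref{theo:example}]
By Lemma~\ref{lemm:Freedman}, we can regard
$$
W:=\Delta\cup(\Sigma\times[0,1))
$$
as a bounded contractible domain in $\R^4$ with boundary $\Sigma\times\{1\}$. We give $W$ the smooth structure of $\R^4$. Set $X:=\cB^4\cup(S^3\times[0,1))$, which is homeomorphic to $\B^4$. Define $h:X\to W$ on $S^3\times[0,1)$ to be the product of the universal covering $S^3\to\Sigma$ with the identity. Since $\Delta$ is contractible, we can extend $h$ continuously so that $h(\cB^4)\subset\Delta$. Then $h$ is proper, and it is a covering of degree $120$ over $W\setminus\Delta$. We orient $X$ so that this covering preserves orientation.

For $0<\varepsilon<1$, set $\Delta_\varepsilon:=\Delta\cup(\Sigma\times[0,\varepsilon])$. This set is simply connected and has connected boundary, which gives the following observation.
\begin{itemize}
\item[$(*)$] If $\Delta_\varepsilon\subset U\subset W$, then every path in $U$ with endpoints outside $\inte\Delta_\varepsilon$ is homotopic in $U$, with fixed endpoints, to a path which misses $\Delta$.
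\end{itemize}

We claim that there is a $2$-handlebody $V\subset W$ such that $\Delta\subset\inte V$. Let $V_0\subset W$ be a compact connected smooth $4$-dimensional submanifold whose interior contains $\Delta_{1/2}$. It has a handle decomposition with one $0$-handle and no $4$-handles. The cocores of the $3$-handles are disjoint arcs with endpoints on $\partial V_0$. By $(*)$, they are homotopic to arcs which miss $\Delta$. In a $4$-manifold, homotopic families of disjoint smooth arcs are ambient isotopic, by general position. So we can assume that the cocores themselves miss $\Delta$. Removing thin open tubular neighbourhoods of them from $V_0$ leaves the required $2$-handlebody $V$.

Set $Y:=h^{-1}(V)$. As $\partial V\subset W\setminus\Delta$, this is a compact topological $4$-manifold, and $h:\partial Y\to\partial V$ is a covering of degree $120$. Choose $\varepsilon$ such that $\Delta_\varepsilon\subset\inte V$, and note that $h^{-1}(\Delta_\varepsilon)$ is a ball. Each point of $V\setminus\Delta_\varepsilon$ can be joined to $\Delta_\varepsilon$ by a path in $V\setminus\Delta$, and such paths can be lifted. So $Y$ is connected.

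By $(*)$, each loop in $V$ based on $\partial\Delta_\varepsilon$ is homotopic to a loop in $V\setminus\Delta$. This lifts to a path in $Y$, starting at any given point over the base point, with both ends in the ball $h^{-1}(\Delta_\varepsilon)$. We close it up by a path in this ball, whose image is a null-homotopic loop in $\Delta_\varepsilon$. Hence $h_*:\pi_1(Y)\to\pi_1(V)$ is onto.

Theorem~\ref{theo:extension} now gives a branched covering $\Phi:Y\to V$ which agrees with $h$ on $\partial Y$. Define $f:=\Phi$ on $Y$, and $f:=h$ on $X\setminus Y$. Then $f:X\to W$ is continuous, open, discrete and proper, and has degree $120$. Its branch set is a closed subset of $Y$, and so is compact. The statement about boundary values is clear from the definition of $h$.
\end{proof}

\section{Proof of Theorem~\ref{theo:qr}}
\label{S:qr}
\begin{proof}[Proof of Theorem~\ref{theo:qr}]
Suppose that $f$ is not injective. By Theorem~\ref{theo:positive} and (\ref{eq:G}), we have $d=4$ and $G\cong\SL(2,5)$, in the notation of Section~\ref{S:shells}. We shall construct a manifold which contradicts Lemma~\ref{lemm:DS}.

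Each $g\in G$ is locally of the form $f^{-1}\circ f$, and so is a quasiconformal self-map of $\widetilde N_1$. As $g$ preserves every $\widetilde N_k$, we have $|g(x)|\to1$ as $|x|\to1$. By the boundary extension and reflection theorems \cite[Sections 17 and 35]{VaisalaBook}, $g$ extends to a homeomorphism of $\widetilde N_1\cup S^3$ which is quasiconformal on $S^3$.

We claim that the extended action is free. Otherwise some subgroup $H$ of prime order $p$ fixes a point $x\in S^3$. For large $k$, let $U_k$ be the intersection of the images under $H$ of the set $\{y\in\B^4:|y-x|<1/k\}$. The sets $U_k$ are open and invariant, and $H$ acts freely on them. By continuity at $x$, each $U_k$ contains a convex set which contains $U_{k'}$ for some $k'>k$. So $\varinjlim H^*(U_k;\F_p)$ is the cohomology of a point. Proposition~\ref{prop:spectral} then gives $H^i(H;\F_p)=0$ for $i>4$, which is false. This proves the claim.

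It follows that, by identifying $\widetilde N_1/G$ with $N_1$, we obtain a compact topological manifold
$$
W^*:=W\cup\bigl((\widetilde N_1\cup S^3)/G\bigr)
$$
with interior $W$ and boundary $S^3/G$. The map $f$ lifts to the universal covering space of $W$. The lift is proper and open, and so is onto. Since $f$ has finite fibres, $\pi_1(W)$ is finite. By Lemma~\ref{lemm:transfer}, both $W^*$ and its universal covering space have the rational homology of a point, and so both have Euler characteristic $1$. Hence $W^*$ is simply connected.

The closed $3$-manifold $S^3/G$ has fundamental group $\SL(2,5)$, and so it is homeomorphic to $\Sigma$ by Perelman's theorem; see \cite{MT}. It inherits a quasiconformal structure from $S^3$. Quasiconformal structures on $3$-manifolds are unique \cite{TV1}, and so there is a quasiconformal homeomorphism $\psi:S^3/G\to\Sigma$. Let $\Pi$ be the $E_8$ plumbing, and set
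$$
X:=W^*\cup_\psi\Pi.
$$
This is a closed simply connected $4$-manifold. As $\Sigma$ is a homology sphere, the free abelian group $H_2(X)$ is the direct sum of $H_2(\Pi)$ and the torsion group $H_2(W^*)$. So $X$ has intersection form $\pm E_8$.

It remains to give $X$ a quasiconformal structure. Lift $\psi$ to a quasiconformal self-map of $S^3$. By \cite{TV2}, the lift extends to a homeomorphism $\Psi$ of $\widehat{\R^4}\setminus\B^4$ which is quasiconformal in the interior. Identify the universal covering space of a smooth collar of $\partial\Pi$ with $\{1\leq|x|<2\}$, so that the deck transformations are rotations. The set
$$
\Omega:=\widetilde N_1\cup\Psi^{-1}(\{1\leq|x|<2\})
$$
is an open neighbourhood of $S^3$. It covers a neighbourhood of $\partial W^*$ in $X$, by the quotient map on $\widetilde N_1\cup S^3$, and by $\Psi$ followed by the quotient map on the rest of $\Omega$.

The deck transformations of this covering are homeomorphisms which are quasiconformal on each side of $S^3$. Since $S^3$ is removable \cite[Section 35]{VaisalaBook}, they are quasiconformal on $\Omega$. Hence the local inverses of the covering are quasiconformally compatible with one another. They are compatible with the smooth charts of $W$ because $f$ is quasiregular, and with those of $\inte\Pi$ because $\Psi$ is quasiconformal. Together these charts form a quasiconformal structure on $X$. This contradicts Lemma~\ref{lemm:DS}, and the proof is complete.
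\end{proof}

\end{document}
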